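\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\setlist[enumerate]{font=\textup}
\usepackage[hidelinks]{hyperref}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{qst}[thm]{Question}
\newtheorem*{nota}{Notation}

\newcommand{\cs}{\mathrm{C}^*}
\newcommand{\inv}{^{-1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Sub}{Sub}

\title{C*-simplicity of groups satisfying a law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

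\begin{abstract}
We prove that a discrete group satisfying a non-trivial law is C*-simple if and only if its amenable radical is trivial. This applies in particular to every group of bounded exponent. More generally, we prove that if a group with trivial amenable radical is not C*-simple, then the point stabilizers of its Furstenberg boundary satisfy no law. Finally, we deduce simplicity criteria for reduced crossed products and reduced groupoid C*-algebras.
\end{abstract}

\maketitle

\section{Introduction}

A discrete group $G$ is called $\cs$-simple when its reduced $\cs$-algebra $\cs_r(G)$ has no non-trivial closed ideals. The first non-trivial examples were the non-abelian free groups, by a theorem of Powers \cite{Powers}. A non-trivial amenable normal subgroup always gives rise to an ideal, so a $\cs$-simple group has trivial amenable radical $\Rad(G)$. Whether this is the only obstruction was a long-standing question, recorded by de la Harpe in \cite{delaHarpe}.

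Kalantar and Kennedy characterized $\cs$-simplicity through the action on the Furstenberg boundary $\partial_FG$ \cite{KK}. Breuillard, Kalantar, Kennedy and Ozawa then proved that triviality of $\Rad(G)$ is equivalent to uniqueness of the trace on $\cs_r(G)$ \cite{BKKO}. Soon afterwards, Le Boudec found groups acting on trees that have trivial amenable radical and are not $\cs$-simple \cite{LeBoudec}; see also \cite{IvanovOmland}. It remains to understand for which groups the two conditions agree. They are known to agree for linear groups \cite{Poznansky,BKKO}, for groups with countably many amenable subgroups \cite{BKKO}, and, by recent work of Barnett, Gondek and Kalantar, for finitely generated groups with rapid decay \cite{BGK}.

This paper concerns groups that satisfy a law, such as groups of bounded exponent and $n$-Engel groups. They contain no non-abelian free subgroups, but they need not be amenable, as Adian showed for free Burnside groups of large odd exponent \cite{Adian}. Olshanskii and Osin proved that these Burnside groups are $\cs$-simple \cite{OlshanskiiOsin}. A second proof appears in \cite{BKKO}, and Adian and Atabekyan treated periodic products \cite{AdianAtabekyan}. All of these arguments rest on detailed information about the relations or the amenable subgroups of the group at hand. To our knowledge, the following question was open even for groups of bounded exponent:
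\begin{center}
\textit{Is a group with trivial amenable radical $\cs$-simple as soon as it satisfies a law?}
\end{center}

We prove that it is.

\begin{introthm}\label{thm:A}
Let $G$ be a discrete group satisfying a law. Then the following are equivalent:
\begin{enumerate}
\item $G$ is $\cs$-simple;
\item $\cs_r(G)$ has a unique tracial state;
\item the amenable radical of $G$ is trivial.
\end{enumerate}
\end{introthm}

No assumption is made on the law or on the cardinality of $G$. In fact, the law only has to hold in a single boundary stabilizer.

\begin{introthm}\label{thm:B}
Let $G$ be a discrete group with trivial amenable radical. Then the following are equivalent:
\begin{enumerate}
\item $G$ is $\cs$-simple;
\item the stabilizer of some point of $\partial_FG$ satisfies a law;
\item the stabilizer of some point of some $G$-boundary satisfies a law.
\end{enumerate}
\end{introthm}

It is essential that one law holds in the whole stabilizer. Indeed, among Le Boudec's groups there are some whose Furstenberg stabilizers are locally finite, see \cite{LeBoudec,LBMB}.

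The content of Theorem \ref{thm:B} is the implication (2)$\Rightarrow$(1). In Le Boudec's examples the boundary stabilizers contain many elements with disjoint supports, and an argument of Ab\'ert \cite{Abert} shows that they satisfy no law. For a general group we have no such elements at our disposal. Instead, we regard the pointwise stabilizers of finite subsets of $\partial_FG$ as neighborhoods of the identity, and study the subgroups normalized by one of them. This point of view is modeled on the work of Caprace, Reid and Willis on locally normal subgroups of totally disconnected groups \cite{CRW1,CRW2}.

The main step, Theorem \ref{thm:abelian}, says that a non-trivial locally normal subgroup with a fixed point is never abelian. It leads to a dichotomy. Either conjugation displaces many locally normal subgroups, and Ab\'ert's argument can be run on these subgroups. Or enough of their intersections are non-trivial, and the argument can be run on the points of the boundary.

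\begin{introcor}\label{cor:C}
Let $G$ be a discrete group in which every amenable subgroup satisfies a law, possibly depending on the subgroup. Then $G/\Rad(G)$ is $\cs$-simple.
\end{introcor}

Simplicity of the $\cs$-algebra of a minimal action, or of a minimal \'etale groupoid, is governed by $\cs$-simplicity of the stabilizers \cite{Ozawa,BrayKennedy,Boldrini}. Theorem \ref{thm:A} therefore has the following consequence. The necessity in (1) holds for all countable groups, and is due to Hartman and Kalantar \cite{HartmanKalantar}.

\begin{introcor}\label{cor:D}
\leavevmode
\begin{enumerate}
\item Let $G$ be a countable group satisfying a law and acting minimally on a compact Hausdorff space $\Omega$. Then $C(\Omega)\rtimes_rG$ is simple if and only if some point stabilizer has trivial amenable radical.
\item Let $\cG$ be a minimal, second-countable, locally compact Hausdorff \'etale groupoid whose unit space is compact, and suppose that each isotropy group satisfies a law. Then $\cs_r(\cG)$ is simple if and only if the units whose isotropy group has trivial amenable radical form a comeager set.
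\end{enumerate}
\end{introcor}

\section{Notation and preliminaries}

\subsection{Groups and laws}
All groups are discrete, and we write $[a,b]=aba\inv b\inv$. The derived series of a group $M$ is denoted by $M=M^{(0)}\geq M^{(1)}\geq\cdots$, and its lower central series by $M=\gamma_1(M)\geq\gamma_2(M)\geq\cdots$. The \emph{amenable radical} $\Rad(G)$ is the largest amenable normal subgroup of $G$. It is characteristic, so if $\Rad(G)$ is trivial, then so is $\Rad(N)$ for every subnormal subgroup $N$.

Suppose that $G$ acts on a set $\Omega$. The stabilizer of $y\in\Omega$ is $G_y$, and for $Y\subseteq\Omega$ we put $G_Y=\bigcap_{y\in Y}G_y$. The set of points fixed by all elements of $E\subseteq G$ is $\Fix(E)$.

Let $w=\ell_n\cdots\ell_1$ be a reduced word of length $n\geq1$ in $d$ variables and their inverses. It is a \emph{law} of $G$ if $w(\mathbf g)=1$ for all $\mathbf g\in G^d$. A group with no law is \emph{lawless}. We set $w_0=1$ and $w_j=\ell_j\cdots\ell_1$.

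Given $\mathbf g\in G^d$, $0\leq i<n$ and $c\in G$, we can change the entry of $\mathbf g$ involved in the letter $\ell_{i+1}$ so as to obtain a tuple $\mathbf g'$ with $\ell_{i+1}(\mathbf g')=\ell_{i+1}(\mathbf g)c$. We call $\mathbf g'$ the \emph{modification of $\mathbf g$ by $c$ at step $i+1$}. The next observation is taken from the proof of \cite[Theorem 1.1]{Abert}.

\begin{lem}\label{lem:abert}
Let $G$ act on a set $\Omega$, let $\omega\in\Omega$, and put $\omega_j=w_j(\mathbf g)\omega$. Let $\mathbf g'$ be the modification of $\mathbf g$ by $c$ at step $i+1$, where $c$ fixes $\omega_0,\dots,\omega_{i-1}$. Then $w_j(\mathbf g')\omega=\omega_j$ for $j\leq i$, and $w_{i+1}(\mathbf g')\omega=\ell_{i+1}(\mathbf g)c\,\omega_i$.
\end{lem}

\begin{proof}
Put $\gamma=\ell_{i+1}(\mathbf g)$. It is enough to check that $\ell_j(\mathbf g')\omega_{j-1}=\omega_j$ for $1\leq j\leq i$. This is clear unless $\ell_j=\ell_{i+1}^{\pm1}$. If $\ell_j=\ell_{i+1}$, then $\gamma c\,\omega_{j-1}=\gamma\omega_{j-1}=\omega_j$. If $\ell_j=\ell_{i+1}\inv$, then $j<i$ because $w$ is reduced, and so $c\inv\gamma\inv\omega_{j-1}=c\inv\omega_j=\omega_j$.
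\end{proof}

\subsection{The Furstenberg boundary}
A \emph{$G$-boundary} is a minimal and strongly proximal compact Hausdorff $G$-space. Thus, given a Radon probability measure $\mu$ on a $G$-boundary and a nonempty open set $W$, there are $g\in G$ with $(g\mu)(W)$ arbitrarily close to $1$. In particular, every finite set can be moved into $W$. The \emph{Furstenberg boundary} $\partial_FG$ is the $G$-boundary that maps continuously and equivariantly onto every other one.

We use the following results of Furman \cite{Furman}, Kalantar and Kennedy \cite{KK}, and Breuillard, Kalantar, Kennedy and Ozawa. They can all be found in \cite[Sections 2, 3 and 5]{BKKO}.

\begin{thm}\label{thm:boundary}
Let $G$ be a group and $X=\partial_FG$.
\begin{enumerate}
\item Every stabilizer $G_x$ is amenable, and the kernel of the action is $\Rad(G)$.
\item The set $\Fix(g)\subseteq X$ is clopen for every $g\in G$.
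\item $G$ is $\cs$-simple if and only if it acts freely on $X$.
\item If $N$ is normal in $G$, then the action of $N$ on $\partial_FN$ extends to an action of $G$, for which $\partial_FN$ is a $G$-boundary.
\end{enumerate}
\end{thm}

By (2) and minimality, a finite subset of one stabilizer has a conjugate in every other stabilizer. Hence the stabilizers are either all trivial or all non-trivial, and they all satisfy the same laws.

The remaining lemmas of this section are variations on arguments from \cite{BKKO,Kennedy,LBMB}. We prove them in the form in which they will be used.

\begin{lem}\label{lem:normal}
Let $N$ be a normal subgroup of $G$. There is a continuous $G$-equivariant surjection $\pi\colon\partial_FG\to\partial_FN$, and $N\cap G_x=N_{\pi(x)}$ for all $x\in\partial_FG$.
\end{lem}

\begin{proof}
The map $\pi$ exists by Theorem \ref{thm:boundary}(4), and clearly $N\cap G_x\subseteq N_{\pi(x)}$. Suppose that $c\in N$ fixes $z=\pi(x)$ but not $x$. The fixed set of $c$ in $\partial_FN$ is open, so $x$ has an open neighborhood $W$ such that $cW\cap W=\emptyset$ and $c$ fixes $\pi(W)$ pointwise.

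The amenable group $N_z$ preserves a probability measure $\mu$ on $\pi\inv(z)$. Choose $g\in G$ with $(g\mu)(W)>1/2$. Then $gz\in\pi(W)$, so $c$ belongs to $N_{gz}=gN_zg\inv$ and preserves $g\mu$. This is incompatible with $cW\cap W=\emptyset$.
\end{proof}

\subsection{Confining sets}
Let $\Sub(G)\subseteq\{0,1\}^G$ be the compact space of subgroups of $G$. The amenable subgroups form a closed subset, since amenability is decided by finitely generated subgroups.

\begin{defn}
A finite set $F\subseteq G$ is \emph{confining in $G$} if there is an amenable subgroup $B\leq G$ such that $B\cap gFg\inv\neq\emptyset$ for all $g\in G$.
\end{defn}

In this language, Kennedy's criterion \cite{Kennedy} says that $G$ is $\cs$-simple if and only if no finite subset of $G\setminus\{1\}$ is confining. We will mostly be interested in sets that are not confining.

\begin{lem}\label{lem:confining}
For a finite set $F\subseteq G$ the following are equivalent:
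\begin{enumerate}
\item $F$ is not confining in $G$;
\item $G_x\cap F=\emptyset$ for some $x\in\partial_FG$;
\item for all amenable subgroups $B_1,\dots,B_r\leq G$ there is $g\in G$ such that $B_i\cap gFg\inv=\emptyset$ for every $i$.
\end{enumerate}
Moreover, if $F$ is contained in a normal subgroup $N$ of $G$, then $F$ is confining in $N$ if and only if it is confining in $G$.
\end{lem}

\begin{proof}
The implication (3)$\Rightarrow$(1) is trivial, and (1)$\Rightarrow$(2) holds because the stabilizers are amenable.

Assume (2), and choose an open neighborhood $W$ of $x$ with $fW\cap W=\emptyset$ for all $f\in F$. Let $\mu_i$ be a $B_i$-invariant probability measure on $\partial_FG$. Applying strong proximality to the average of the $\mu_i$, we find $g\in G$ with $(g\inv\mu_i)(W)>1/2$ for all $i$. No element of $F$ preserves $g\inv\mu_i$, and hence $g\inv B_ig\cap F=\emptyset$.

The last assertion follows from (2) and Lemma \ref{lem:normal}.
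\end{proof}

\begin{lem}\label{lem:fg}
Let $F\subseteq G$ be finite and not confining in $G$. There is a finitely generated subgroup $H_0\leq G$ containing $F$ such that $F$ is not confining in any subgroup $H$ with $H_0\leq H\leq G$. Furthermore, the element $g$ in Lemma \ref{lem:confining}(3) can always be chosen in $H_0$.
\end{lem}

\begin{proof}
The open sets $\{B\colon B\cap gFg\inv=\emptyset\}$, for $g\in G$, cover the compact set of amenable subgroups of $G$. Let $g_1,\dots,g_m$ index a finite subcover, and put $H_0=\langle F,g_1,\dots,g_m\rangle$. The first assertion is then clear. For the second, apply Lemma \ref{lem:confining} in $H_0$ to the subgroups $B_i\cap H_0$.
\end{proof}

\section{Abelian locally normal subgroups}

\begin{defn}
A subgroup $R\leq G$ is \emph{locally normal} if it is normalized by $G_Y$ for some finite set $Y\subseteq\partial_FG$.
\end{defn}

Conjugates and finite intersections of locally normal subgroups are locally normal, and so is every $G_Y$ with $Y$ finite. The aim of this section is to rule out abelian ones. The proof takes place inside a subgroup $M$ of $G$, and it involves both the groups $M\cap G_x$ and the stabilizers of $\partial_FM$. To treat the two families together we introduce some terminology.

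Let $M$ be a group, and let $\cB\subseteq\Sub(M)$ be a closed conjugation-invariant set of amenable subgroups that contains $M_z$ for every $z\in\partial_FM$.
\begin{itemize}
\item An element $c\in M$ is \emph{anchored} if there is a finite set $F_c\subseteq M$, not confining in $M$, such that every $B\in\cB$ disjoint from $F_c$ contains $c$.
\item A subgroup $H\leq M$ \emph{clears} a finite set $F\subseteq M$ if for all $B_1,\dots,B_r\in\cB$ there is $h\in H$ such that $B_i\cap hFh\inv=\emptyset$ for every $i$.
\end{itemize}
Conjugates of anchored elements are anchored. If $c$ is anchored and $H$ clears $F_c$, then every finite intersection of members of $\cB$ contains an $H$-conjugate of $c$.

\begin{prop}\label{prop:derived}
Suppose that $M$ is generated by anchored elements. Then for every $t\geq0$ the subgroup $N=M^{(t)}$ has the following properties:
\begin{enumerate}
\item $N$ is generated by anchored elements;
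\item $(B_1\cap\dots\cap B_r)N=M$ for all $B_1,\dots,B_r\in\cB$;
\item every finite subset of $M$ that is not confining in $M$ is cleared by a finitely generated subgroup of $N$.
\end{enumerate}
\end{prop}

\begin{proof}
We first show that (2) implies (3) for any normal subgroup $N$ of $M$. Let $F$ be finite and not confining, and choose $z\in\partial_FM$ with $M_z\cap F=\emptyset$. Suppose that $B\in\cB$ contains some $f\in F$. By (2) we can write $f=bn$ with $b\in B\cap M_z$ and $n\in N$. Then $n\in B$ and $n\notin M_z$. Thus every member of the compact set $\{B\in\cB\colon B\cap F\neq\emptyset\}$ meets $N\setminus M_z$. By compactness, they all meet one finite set $F'\subseteq N\setminus M_z$.

By Lemma \ref{lem:confining}, the set $F'$ is confining neither in $M$ nor in $N$. Lemma \ref{lem:fg}, applied in $N$ to the subgroups $B_i\cap N$, yields a finitely generated subgroup of $N$ that clears $F'$. A member of $\cB$ disjoint from $F'$ is disjoint from $F$, so the same subgroup clears $F$.

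We now argue by induction on $t$. For $t=0$, properties (1) and (2) are clear. Assume that $N=M^{(t)}$ satisfies (1)--(3). We prove (2) and (1) for $[N,N]$.

Let $I$ be a finite intersection of members of $\cB$. By (3), every anchored element of $N$ has an $N$-conjugate in $I\cap N$. Together with (1), this gives $(I\cap N)[N,N]=N$. Since $IN=M$, we obtain $I[N,N]=M$.

Let $N_1$ be the subgroup generated by the anchored elements lying in $[N,N]$. It is normal in $M$. To see that $N_1=[N,N]$, it suffices by (1) to show that $[c,c']\in N_1$ for all anchored $c,c'\in N$. By (1) and (3), there are anchored elements $d_1,\dots,d_s\in N$ such that $H=\langle d_1,\dots,d_s\rangle$ contains $c$ and $c'$ and clears $F_c$. Choose $z_i\in\partial_FM$ with $M_{z_i}\cap F_{d_i}=\emptyset$, and then $h\in H$ such that $M_{z_i}\cap hF_ch\inv=\emptyset$ for all $i$.

The finite set $F_{d_i}\cup hF_ch\inv$ is disjoint from $M_{z_i}$, so it is not confining. Every $B\in\cB$ disjoint from it contains both $d_i$ and $hch\inv$. Hence $[hch\inv,d_i]$ is anchored, and so it belongs to $N_1$. This shows that the image of $hch\inv$ in $HN_1/N_1$ is central. As $h\in H$, the image of $c$ is central too, and $[c,c']\in N_1$.
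\end{proof}

\begin{thm}\label{thm:abelian}
Let $G$ be a group with trivial amenable radical, and let $R\leq G$ be abelian and locally normal. Then no non-trivial element of $R$ fixes a point of $\partial_FG$.
\end{thm}

\begin{proof}
Write $X=\partial_FG$, and suppose that some $k\in R\setminus\{1\}$ has a fixed point. We construct a subgroup $M\leq G$ that is both non-amenable and solvable.

\smallskip
\emph{Step 1: construction of $M$.}
The set $\Fix(k)$ is open, nonempty and different from $X$. By minimality of the action, there is a finite set $F$ of conjugates of $k$ with $X=\bigcup_{f\in F}\Fix(f)$. Choose $F$ minimal under inclusion. Then $|F|\geq2$, and by Lemma \ref{lem:confining} none of the sets $F\setminus\{f\}$, for $f\in F$, is confining in $G$. These sets lie in the normal closure $N$ of $R$, so they are not confining in $N$ either.

By Lemma \ref{lem:fg}, they remain non-confining in every sufficiently large finitely generated subgroup of $N$. Hence there are conjugates $R_1,\dots,R_s$ of $R$ and elements $d_i\in R_i$ such that
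\[
H=\langle d_1,\dots,d_s\rangle
\]
contains $F$, and no $F\setminus\{f\}$ is confining in $H$. Let $M$ be the normal closure of $F$ in $H$. For $h\in H$ and $f\in F$, the set $h(F\setminus\{f\})h\inv$ is not confining in $H$, and therefore not in $M$. In an amenable group every nonempty finite set is confining, so $M$ is not amenable.

Let $\cB$ be the set of amenable subgroups of $M$ that meet $hFh\inv$ for all $h\in H$. It is closed and conjugation-invariant. It contains $M\cap G_x$ for every $x\in X$, because the fixed sets of the elements of $hFh\inv$ cover $X$. In particular each $hFh\inv$ is confining in $M$, so by Lemma \ref{lem:confining} the set $\cB$ also contains $M_z$ for every $z\in\partial_FM$. The generator $hfh\inv$ of $M$ is anchored, as witnessed by $h(F\setminus\{f\})h\inv$. Thus Proposition \ref{prop:derived} applies to $M$ and $\cB$.

\smallskip
\emph{Step 2: a nilpotent subgroup.}
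This step adapts a commensuration argument from \cite{CRW2}. Choose a finite set $Y_0\subseteq X$ such that $A=G_{Y_0}$ normalizes every $R_i$. The groups $R_i\cap A$ are abelian and normal in $A$. By Fitting's theorem they generate a normal subgroup $K$ of $A$ that is nilpotent of class at most $s$. We claim that for all $g,u\in H$ there is a finite set $Y\subseteq X$ such that
\begin{equation}\label{eq:comm}
[a,g]\in uKu\inv\qquad\text{for all }a\in G_Y.
\end{equation}

After conjugating by $u\inv$ we may assume that $u=1$. Consider the elements $g\in G$ for which there is a finite set $Y\supseteq Y_0$ with $gag\inv\in aK$ for all $a\in G_Y$. Every $g\in R_i$ has this property, with $Y=Y_0\cup g\inv Y_0$, since then $a\inv gag\inv\in R_i\cap A$. If $g$ and $g'$ have the property, with sets $Y$ and $Y'$, then so does $gg'$, with the set $Y'\cup (g')\inv Y$. Hence all elements of $H$ have it, and \eqref{eq:comm} follows.

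Put $O_0=H$, and for $i\geq1$ let $O_i$ be the normal closure in $H$ of $\gamma_i(K\cap H)$. Then $O_{s+1}$ is trivial. We claim that for all $i\geq0$, $g\in H$ and $g'\in O_i$ there is a finite set $Y\subseteq X$ such that
\begin{equation}\label{eq:double}
[[a,g],g']\in O_{i+1}\qquad\text{for all }a\in H\cap G_Y.
\end{equation}
For $i=0$ this holds because $[a,g]\in K\cap H\subseteq O_1$ by \eqref{eq:comm}. For $i\geq1$, write $g'$ as a product of elements of finitely many groups $u_j\gamma_i(K\cap H)u_j\inv$, with $u_j\in H$. By \eqref{eq:comm}, for a suitable $Y$ the element $[a,g]$ lies in every $u_j(K\cap H)u_j\inv$. It then commutes with each factor of $g'$ modulo $O_{i+1}$.

\smallskip
\emph{Step 3: $M$ is solvable.}
Since $M\leq O_0$ and $O_{s+1}$ is trivial, it is enough to show that $M^{(t)}\leq O_i$ implies $M^{(t+2)}\leq O_{i+1}$.

Let $c\in M^{(t)}$ be anchored and let $g_1,g_2\in M^{(t)}$. By Proposition \ref{prop:derived}(3), there is a subgroup $L\leq M^{(t)}$, generated by a finite set $S$, that contains $c,g_1,g_2$ and clears $F_c$. Choose a finite set $Y$ such that \eqref{eq:double} holds for all $g,g'\in S$. The groups $M\cap G_y$, for $y\in Y$, belong to $\cB$, so some $L$-conjugate $a$ of $c$ lies in $G_Y$.

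By \eqref{eq:double}, the image of $[a,g]$ in $LO_{i+1}/O_{i+1}$ is central for every $g\in S$. Hence the image of $a$ lies in the second center of this group, and so does the image of its conjugate $c$. In particular $[[c,g_1],g_2]\in O_{i+1}$.

As $g_1$ and $g_2$ were arbitrary, every anchored element of $M^{(t)}$ maps into the second center of $M^{(t)}O_{i+1}/O_{i+1}$. By Proposition \ref{prop:derived}(1), that group is nilpotent of class at most $2$. Therefore $M^{(t+2)}\leq O_{i+1}$.

Thus $M$ is solvable, which contradicts Step 1.
\end{proof}

\section{Displacement of locally normal subgroups}

\begin{nota}
In this section $G$ is a group with trivial amenable radical and $X=\partial_FG$. We denote by $\cL(G)$ the set of non-trivial locally normal subgroups of $G$ that are contained in the stabilizer of some point of $X$.
\end{nota}

The set $\cL(G)$ is invariant under conjugation. It contains the intersection of any two of its members, provided that this intersection is non-trivial. By Theorem \ref{thm:abelian}, it contains no abelian group. The next two lemmas are counterparts of results on locally normal subgroups in \cite[Section 3]{CRW1}.

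\begin{lem}\label{lem:small}
If $R\in\cL(G)$ and $Y\subseteq X$ is finite, then $R\cap G_Y\in\cL(G)$.
\end{lem}

\begin{proof}
Only non-triviality needs proof, so we may enlarge $Y$ and assume that $G_Y$ normalizes $R$. Let $k\in R\setminus\{1\}$. By Theorem \ref{thm:abelian}, the group $\langle k\rangle$ is not locally normal. Hence some $a\in G_{Y\cup k\inv Y}$ does not commute with $k$. Then $[k,a]$ is a non-trivial element of $R\cap G_Y$.
\end{proof}

\begin{lem}\label{lem:commute}
Let $R,R'\in\cL(G)$ with $R\cap R'=\{1\}$, and let $r\in R$. Then $r$ centralizes $R'\cap G_Y$ for some finite set $Y\subseteq X$.
\end{lem}

\begin{proof}
Choose a finite set $Y_0$ such that $A=G_{Y_0}$ normalizes $R$ and $R'$. The groups $R\cap A$ and $R'\cap A$ are normal in $A$ and intersect trivially, so they commute. Put
\[
Y=Y_0\cup rY_0\cup r\inv Y_0,\qquad S=R'\cap G_Y,\qquad D=\langle[r,s]\colon s\in S\rangle.
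\]
For $s\in S$ we have $[r,s]\in R\cap A\cap rAr\inv$. Now $R\cap A$ commutes with $S$, and $R\cap rAr\inv=r(R\cap A)r\inv$ commutes with $rSr\inv$. Hence $[r,s]$ commutes with $[r,s']=(rs'r\inv)(s')\inv$ for every $s'\in S$. So $D$ is an abelian subgroup of $R$.

Let $a\in G_Y$. Then $a$ normalizes $S$, and $ara\inv=r\rho$, where $\rho=r\inv ara\inv\in R\cap A$ commutes with $S$. It follows that
\[
a[r,s]a\inv=[r\rho,asa\inv]=[r,asa\inv]\in D\qquad\text{for all }s\in S.
\]
Thus $D$ is locally normal. It fixes a point, so it is trivial by Theorem \ref{thm:abelian}.
\end{proof}

We now single out the elements that displace no member of $\cL(G)$:
\[
J(G)=\{g\in G\colon R\cap gRg\inv\neq\{1\}\text{ for all }R\in\cL(G)\}.
\]

\begin{lem}\label{lem:J}
The set $J(G)$ is a normal subgroup of $G$. If $R\in\cL(G)$ and $g_1,\dots,g_m\in J(G)$, then $\bigcap_{i=1}^m g_iRg_i\inv\neq\{1\}$.
\end{lem}

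\begin{proof}
Clearly $J(G)$ contains $1$ and is closed under inversion and conjugation. Let $g,h\in J(G)$ and $R\in\cL(G)$. Then $R'=R\cap hRh\inv$ belongs to $\cL(G)$, and
\[
\{1\}\neq R'\cap gR'g\inv\leq R\cap ghR(gh)\inv.
\]
So $gh\in J(G)$. For the second assertion, put $R_0=R$ and $R_i=R_{i-1}\cap g_iR_{i-1}g_i\inv$. All of these groups belong to $\cL(G)$, and $R_m$ lies in the stated intersection.
\end{proof}

We first treat the case in which every non-trivial element with a fixed point displaces some member of $\cL(G)$.

\begin{prop}\label{prop:subgroups}
Suppose that $G$ is not $\cs$-simple and that $J(G)$ is $\cs$-simple. Then $G_x$ is lawless for every $x\in X$.
\end{prop}

\begin{proof}
By Theorem \ref{thm:boundary}(3) and Lemma \ref{lem:normal}, we have $G_x\neq\{1\}$ and $J(G)\cap G_x=\{1\}$. Let $w=\ell_n\cdots\ell_1$ be a reduced word in $d$ variables, with $n\geq1$. We prove by induction on $i\leq n$ that there are $\mathbf g\in (G_x)^d$ and $P\in\cL(G)$ with $P\leq G_x$ such that the groups
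\[
P_j=w_j(\mathbf g)Pw_j(\mathbf g)\inv,\qquad 0\leq j\leq i,
\]
have pairwise trivial intersections. For $i=n$ this gives $P_n\neq P_0$, and so $w(\mathbf g)\neq1$. For $i=0$ we take $P=G_x$ and any $\mathbf g$.

Suppose that $\mathbf g$ and $P$ work for some $i<n$, and put $\gamma=\ell_{i+1}(\mathbf g)$. If $\gamma P_i\gamma\inv$ meets each of $P_0,\dots,P_i$ trivially, there is nothing to do. Otherwise, there is $m\leq i$ such that
\[
Q=P_i\cap\gamma\inv P_m\gamma
\]
belongs to $\cL(G)$. Pick $q\in Q\setminus\{1\}$. Since $q\in G_x$, we have $q\notin J(G)$, so $R\cap qRq\inv=\{1\}$ for some $R\in\cL(G)$. If $R\cap Q$ were trivial, then by Lemmas \ref{lem:small} and \ref{lem:commute} the element $q$ would centralize a non-trivial subgroup of $R$, which is impossible. Hence $Q_1=R\cap Q$ belongs to $\cL(G)$, and $Q_1\cap qQ_1q\inv=\{1\}$.

Put $v=w_m(\mathbf g)w_i(\mathbf g)\inv$. We claim that there are $c\in\{1,q\}$ and $Q_2\in\cL(G)$ with $Q_2\leq Q_1$ such that
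\begin{equation}\label{eq:sep}
(\gamma c)Q_2(\gamma c)\inv\cap vQ_2v\inv=\{1\}.
\end{equation}
If $\gamma Q_1\gamma\inv\cap vQ_1v\inv$ is trivial, take $c=1$ and $Q_2=Q_1$. If not, take $c=q$ and $Q_2=Q_1\cap v\inv\gamma Q_1\gamma\inv v$. The two groups in \eqref{eq:sep} then lie in $\gamma qQ_1q\inv\gamma\inv$ and $\gamma Q_1\gamma\inv$ respectively, and these intersect trivially.

Since $c\in P_i$, Lemma \ref{lem:commute} provides for each $j<i$ a finite set $Y_j$ such that $c$ centralizes $P_j\cap G_{Y_j}$. Define
\[
Y=\bigcup_{j<i}w_j(\mathbf g)\inv Y_j,\qquad P'=w_i(\mathbf g)\inv Q_2w_i(\mathbf g)\cap G_Y.
\]
Then $P'\leq P$, and $P'\in\cL(G)$ by Lemma \ref{lem:small}. For $j\leq i$ put $P'_j=w_j(\mathbf g)P'w_j(\mathbf g)\inv\leq P_j$. The element $c$ centralizes $P'_0,\dots,P'_{i-1}$.

Let $\mathbf g'\in(G_x)^d$ be the modification of $\mathbf g$ by $c$ at step $i+1$. We apply Lemma \ref{lem:abert} to the conjugation action on subgroups. It shows that the groups associated with $\mathbf g'$ and $P'$ are $P'_0,\dots,P'_i$, followed by
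\[
P'_{i+1}=(\gamma c)P'_i(\gamma c)\inv\leq(\gamma c)Q_2(\gamma c)\inv\leq\gamma Q\gamma\inv\leq P_m.
\]
Hence $P'_{i+1}$ meets $P'_j$ trivially for all $j\leq i$ with $j\neq m$. It meets $P'_m\leq vQ_2v\inv$ trivially by \eqref{eq:sep}. This completes the induction.
\end{proof}

In the opposite case we iterate the construction of $J(G)$. Define a subnormal series by
\[
\Gamma_0=G,\qquad\Gamma_{t+1}=J(\Gamma_t).
\]
Each $\Gamma_t$ has trivial amenable radical, and $J(\Gamma_t)$ is formed using the boundary $\partial_F\Gamma_t$. Composing the maps of Lemma \ref{lem:normal}, we obtain continuous $\Gamma_t$-equivariant surjections $\pi_t\colon X\to\partial_F\Gamma_t$ with
\begin{equation}\label{eq:pit}
\Gamma_t\cap G_x=(\Gamma_t)_{\pi_t(x)}\qquad\text{for all }x\in X.
\end{equation}

\begin{prop}\label{prop:points}
Let $n\geq1$, and suppose that $\Gamma_n$ is not $\cs$-simple. Then the stabilizers $G_x$, for $x\in X$, satisfy no law of length $n$.
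\end{prop}

\begin{proof}
For $y\in X$ and a finite set $Z\subseteq X$, we make the following recursive definition.
\begin{itemize}
\item The point $y$ is \emph{$0$-free over $Z$} if $y\notin Z$.
\item The point $y$ is \emph{$(j+1)$-free over $Z$} if for every $Z'\subseteq X$ with $|Z'|\leq n+1$ there is $c\in G_Z$ such that $cy$ is $j$-free over $Z'$.
\end{itemize}
These relations are invariant under simultaneous translation of $y$ and $Z$. An induction with $Z'=\{y\}$ shows that a point that is $j$-free over $Z$ does not belong to $Z$.

\smallskip
\emph{Claim.} For each $0\leq j\leq n$ there are $k\in\Gamma_{n-j}\setminus\{1\}$ and a finite set $E\subseteq\Gamma_{n-j}$ with $\Fix(E)\neq\emptyset$, such that every point moved by $k$ is $j$-free over every finite subset of $\Fix(E)$.

\smallskip
By hypothesis and \eqref{eq:pit}, some $k\in\Gamma_n\setminus\{1\}$ fixes a point of $X$. For $j=0$ we take this $k$ and $E=\{k\}$.

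Suppose that $k$ and $E$ work for some $j<n$. Put $t=n-j$ and $U=\Fix(E)$, and note that $k$ fixes $U$ pointwise. Choose $x\in U$. By \eqref{eq:pit}, the set $U$ is the preimage under $\pi_t$ of a nonempty open subset of $\partial_F\Gamma_t$. Hence every finite subset of $X$ lies in a $\Gamma_t$-translate of $U$. By compactness of $X^{n+1}$, there are $g_1,\dots,g_m\in\Gamma_t$ such that $x\in g_iU$ for all $i$, and every subset of $X$ with at most $n+1$ elements is contained in some $g_iU$.

Let $Y=\{g_1\inv x,\dots,g_m\inv x\}\subseteq U$, and let $R$ be the normal closure of $k$ in $\Gamma_{t-1}\cap G_Y$. By \eqref{eq:pit} we have $R\in\cL(\Gamma_{t-1})$. Since the $g_i$ belong to $J(\Gamma_{t-1})$, Lemma \ref{lem:J} gives an element
\[
1\neq k'\in\bigcap_{i=1}^m g_iRg_i\inv\leq\Gamma_{t-1}.
\]
Put $k_i=g_ikg_i\inv$. The group $g_iRg_i\inv$ is generated by conjugates of $k_i$ under elements of $\Gamma_{t-1}\cap G_x$. So there is a finite set $E'\subseteq\Gamma_{t-1}\cap G_x$ such that
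\begin{equation}\label{eq:kprime}
k'\in\langle c\inv k_ic\colon c\in E'\rangle\qquad\text{for every }i.
\end{equation}

We check that $k'$ and $E'$ work for $j+1$. The set $\Fix(E')$ contains $x$. Let $y$ be moved by $k'$, let $Z\subseteq\Fix(E')$ be finite, and let $Z'\subseteq X$ have at most $n+1$ elements. Choose $i$ with $Z'\subseteq g_iU$. By \eqref{eq:kprime}, there is $c\in E'\subseteq G_Z$ such that $k_i$ moves $cy$. The inductive hypothesis, translated by $g_i$, shows that $cy$ is $j$-free over $Z'$. This proves the claim.

\smallskip
The action of $G$ on $X$ is faithful, so the case $j=n$ of the claim provides $x,y\in X$ such that $y$ is $n$-free over $\{x\}$. Let $w=\ell_n\cdots\ell_1$ be a reduced word in $d$ variables. We prove by induction on $i\leq n$ that there is $\mathbf g\in(G_x)^d$ such that, writing $y_j=w_j(\mathbf g)y$, the point $y_i$ is $(n-i)$-free over
\[
Z_i=\{x,y_0,\dots,y_{i-1}\}.
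\]
For $i=0$ any $\mathbf g$ will do. Suppose that $\mathbf g$ works for some $i<n$, and put $\gamma=\ell_{i+1}(\mathbf g)$. The set $\gamma\inv Z_{i+1}$ has at most $n+1$ elements, so there is $c\in G_{Z_i}$ such that $cy_i$ is $(n-i-1)$-free over it. Modify $\mathbf g$ by $c$ at step $i+1$. The new tuple lies in $(G_x)^d$. By Lemma \ref{lem:abert}, the points $y_0,\dots,y_i$ are unchanged, and $y_{i+1}$ becomes $\gamma cy_i$, which is $(n-i-1)$-free over $Z_{i+1}$.

For $i=n$ we obtain $y_n\notin Z_n$, and hence $w(\mathbf g)y\neq y$. Thus $w$ is not a law of $G_x$. All stabilizers satisfy the same laws, so the proof is complete.
\end{proof}

\section{Proof of the main theorem}

\begin{thm}\label{thm:main}
Let $G$ be a group with trivial amenable radical. If $G$ is not $\cs$-simple, then $G_x$ is lawless for every $x\in\partial_FG$.
\end{thm}

\begin{proof}
Consider the series $\Gamma_0=G$, $\Gamma_{t+1}=J(\Gamma_t)$. If none of its terms is $\cs$-simple, then Proposition \ref{prop:points} applies for every $n$, and $G_x$ is lawless.

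Otherwise there is $t\geq0$ such that $\Gamma_t$ is not $\cs$-simple and $J(\Gamma_t)$ is $\cs$-simple. By Proposition \ref{prop:subgroups} applied to $\Gamma_t$, the group $(\Gamma_t)_{\pi_t(x)}$ is lawless. By \eqref{eq:pit}, it is a subgroup of $G_x$.
\end{proof}

The results announced in the introduction now follow.

\begin{proof}[Proof of Theorem \ref{thm:B}]
The implication (1)$\Rightarrow$(2) holds by Theorem \ref{thm:boundary}(3), and (2)$\Rightarrow$(3) is trivial. Every $G$-boundary is an equivariant image of $\partial_FG$, so each of its point stabilizers contains a stabilizer of $\partial_FG$. This gives (3)$\Rightarrow$(2). Finally, (2)$\Rightarrow$(1) is Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Conditions (2) and (3) are equivalent for every group by \cite[Theorem 1.3]{BKKO}. The implication (1)$\Rightarrow$(3) follows from parts (1) and (3) of Theorem \ref{thm:boundary}. Laws pass to subgroups, so (3)$\Rightarrow$(1) follows from Theorem \ref{thm:B}.
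\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
The group $G/\Rad(G)$ has trivial amenable radical. Each of its amenable subgroups is the image of an amenable subgroup of $G$, and hence satisfies a law. This applies in particular to its Furstenberg stabilizers, so Theorem \ref{thm:B} gives the conclusion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:D}]
For a minimal action of a countable group on a compact Hausdorff space, the reduced crossed product is simple if and only if some stabilizer is $\cs$-simple. One direction is due to Ozawa \cite[Theorem 14]{Ozawa} and the other to Bray and Kennedy \cite{BrayKennedy}. For a groupoid as in (2), Boldrini proved that $\cs_r(\cG)$ is simple if and only if the units with $\cs$-simple isotropy group form a comeager set \cite{Boldrini}. In both cases it remains to apply Theorem \ref{thm:A} to the stabilizers.
\end{proof}

Our argument uses the maximality of the Furstenberg stabilizers, through Lemma \ref{lem:confining}. It therefore leaves open the corresponding statement for smaller confined subgroups.

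\begin{qst}
Let $G$ be a group with trivial amenable radical, and let $B\leq G$ be an amenable subgroup all of whose conjugates meet a fixed finite subset of $G\setminus\{1\}$. Must $B$ be lawless?
\end{qst}

\begin{thebibliography}{99}

\bibitem{Abert} M.~Ab\'ert, \emph{Group laws and free subgroups in topological groups}, Bull. London Math. Soc. \textbf{37} (2005), 525--534.

\bibitem{Adian} S.~I. Adian, \emph{Random walks on free periodic groups}, Math. USSR-Izv. \textbf{21} (1983), 425--434.

\bibitem{AdianAtabekyan} S.~I. Adian and V.~S. Atabekyan, \emph{$\cs$-simplicity of $n$-periodic products}, Math. Notes \textbf{99} (2016), 631--635.

\bibitem{BGK} C.~Barnett, J.~Gondek and M.~Kalantar, \emph{Groups with rapid decay and trivial amenable radical are $\cs$-simple}, arXiv:2610.08891.

\bibitem{Boldrini} P.~Boldrini, \emph{A characterization of simplicity of reduced groupoid $\cs$-algebras}, arXiv:2609.21553.

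\bibitem{BrayKennedy} T.~Bray and M.~Kennedy, \emph{Simplicity of reduced crossed products}, arXiv:2608.17025.

\bibitem{BKKO} E.~Breuillard, M.~Kalantar, M.~Kennedy and N.~Ozawa, \emph{$\cs$-simplicity and the unique trace property for discrete groups}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{126} (2017), 35--71.

\bibitem{CRW1} P.-E. Caprace, C.~D. Reid and G.~A. Willis, \emph{Locally normal subgroups of totally disconnected groups. Part I: General theory}, Forum Math. Sigma \textbf{5} (2017), e11.

\bibitem{CRW2} P.-E. Caprace, C.~D. Reid and G.~A. Willis, \emph{Locally normal subgroups of totally disconnected groups. Part II: Compactly generated simple groups}, Forum Math. Sigma \textbf{5} (2017), e12.

\bibitem{Furman} A.~Furman, \emph{On minimal strongly proximal actions of locally compact groups}, Israel J. Math. \textbf{136} (2003), 173--187.

\bibitem{delaHarpe} P.~de la Harpe, \emph{On simplicity of reduced $\cs$-algebras of groups}, Bull. London Math. Soc. \textbf{39} (2007), 1--26.

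\bibitem{HartmanKalantar} Y.~Hartman and M.~Kalantar, \emph{Stabilizer subgroups and the simplicity of reduced crossed products}, arXiv:2605.22430.

\bibitem{IvanovOmland} N.~A. Ivanov and T.~Omland, \emph{$\cs$-simplicity of free products with amalgamation and radical classes of groups}, J. Funct. Anal. \textbf{272} (2017), 3712--3741.

\bibitem{KK} M.~Kalantar and M.~Kennedy, \emph{Boundaries of reduced $\cs$-algebras of discrete groups}, J. Reine Angew. Math. \textbf{727} (2017), 247--267.

\bibitem{Kennedy} M.~Kennedy, \emph{An intrinsic characterization of $\cs$-simplicity}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{53} (2020), 1105--1119.

\bibitem{LeBoudec} A.~Le Boudec, \emph{$\cs$-simplicity and the amenable radical}, Invent. Math. \textbf{209} (2017), 159--174.

\bibitem{LBMB} A.~Le Boudec and N.~Matte Bon, \emph{Subgroup dynamics and $\cs$-simplicity of groups of homeomorphisms}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{51} (2018), 557--602.

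\bibitem{OlshanskiiOsin} A.~Yu. Olshanskii and D.~V. Osin, \emph{$\cs$-simple groups without free subgroups}, Groups Geom. Dyn. \textbf{8} (2014), 933--983.

\bibitem{Ozawa} N.~Ozawa, \emph{Lecture on the Furstenberg boundary and $\cs$-simplicity}, lecture notes, 2014.

\bibitem{Powers} R.~T. Powers, \emph{Simplicity of the $\cs$-algebra associated with the free group on two generators}, Duke Math. J. \textbf{42} (1975), 151--156.

\bibitem{Poznansky} T.~Poznansky, \emph{Characterization of linear groups whose reduced $\cs$-algebras are simple}, arXiv:0812.2486.

\end{thebibliography}

\end{document}
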